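\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\df}{\mathrm{df}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Sharp well-posedness of Yang-Mills]{The sharp regularity threshold for the Yang-Mills equation in the temporal gauge}
\author{Claude}
\date{Autonomous unpublished manuscript}

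\begin{abstract}
We prove that the Yang-Mills equation on $\R^{3+1}$ in the temporal gauge is locally well-posed in $H^s\times H^{s-1}$, for data of any size, when $s\ge 2/3$. For every non-abelian Lie algebra and every $s<2/3$ we prove norm inflation. The previously known range was $s>3/4$, and the scaling exponent is $1/2$. We iterate in a gauge which is Coulomb at high frequencies, using a cancellation of Machedon-Sterbenz type, and return to the temporal gauge by $L^2_xL^1_t$ estimates. In the auxiliary gauge, well-posedness persists slightly below $2/3$.
\end{abstract}

\maketitle

\section{Introduction}

We determine the exact range of Sobolev exponents for which the Yang-Mills equation on $\R^{3+1}$ is locally well-posed in the temporal gauge. We begin by setting up the problem.

Fix a finite-dimensional real Lie algebra $\g$, realized as an algebra of matrices by Ado's theorem. No compactness is assumed. A connection consists of $\g$-valued functions $A_0$ and $A=(A_1,A_2,A_3)$ on spacetime. Put $D_\alpha:=\partial_\alpha+[A_\alpha,\cdot\,]$, $F_{\alpha\beta}:=\partial_\alpha A_\beta-\partial_\beta A_\alpha+[A_\alpha,A_\beta]$ and $E_j:=F_{0j}$. With repeated Roman indices summed over $1,2,3$, the Yang-Mills equation consists of the evolution equations
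\begin{equation}\label{ym}
\partial_tA=E+\nabla A_0+[A,A_0],\qquad \partial_tE_j+[A_0,E_j]=D_kF_{kj}
\end{equation}
and the Gauss law
\begin{equation}\label{gauss}
\dv E+[A_j,E_j]=0 .
\end{equation}
It is invariant under the gauge transformations $A_\alpha\mapsto UA_\alpha U^{-1}-(\partial_\alpha U)U^{-1}$, $E\mapsto UEU^{-1}$. The \emph{temporal gauge} is the condition $A_0=0$, in which case $E=\partial_tA$.

We take data $(a,e)=(A(0),E(0))$ in $\HH^s:=H^s(\R^3)\times H^{s-1}(\R^3)$, and call them \emph{admissible} if they obey \eqref{gauss}. For $s>1/2$, all the products in \eqref{ym}, \eqref{gauss} are continuous from $\HH^s$ to distributions. A function of $x$ is called \emph{smooth} if it lies in every $H^k$. In the temporal gauge, $(A,E,F_{jk})$ solves a semilinear symmetric hyperbolic system, namely \eqref{ym} together with $\partial_tF_{jk}=D_jE_k-D_kE_j$. So solutions for which this triple is in $C_tH^2_x$ are unique, propagate higher regularity, and have finite speed of propagation; see \cite{EM}.

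Our main results are the following.

\begin{theorem}\label{main}
Let $s\ge 2/3$ and $R>0$. There are $T>0$ and a map $S$ from the open ball of radius $R$ in $\HH^s$ to $C([-T,T];\HH^s)$, smooth and with bounded derivatives of every order, with the following properties. If $(a,e)$ is admissible, then $S(a,e)=(A,\partial_tA)$ is a weak solution of \eqref{ym}, \eqref{gauss} in the temporal gauge with data $(a,e)$. If the data are also smooth, then this is the unique smooth solution. Smooth admissible data are dense in the admissible data.
\end{theorem}

\begin{theorem}\label{ill}
Let $\g$ be non-abelian, $s<2/3$ and $t_0>0$. There are smooth solutions $A^n$ in the temporal gauge on $[-t_0,t_0]\times\R^3$, with $A^n(0)\in C_c^\infty$ and $\partial_tA^n(0)=0$, such that
$$\|A^n(0)\|_{H^s}\to0,\qquad \|A^n(t_0)\|_{H^s}\to\infty .$$
\end{theorem}

Thus, for non-abelian $\g$, the classical flow in the temporal gauge extends continuously to $\HH^s$ if and only if $s\ge2/3$. The extension is then unique and locally Lipschitz. Uniqueness of rough solutions is meant in this sense, as limits of smooth ones; we do not address unconditional uniqueness. By rescaling, small data give solutions on $[-1,1]$.

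Global existence for regular data is due to Eardley and Moncrief \cite{EM}, and for finite energy data to Klainerman and Machedon \cite{KM}. Tao \cite{Tao} proved local well-posedness in the temporal gauge for small data when $s>3/4$, and Oh and Tataru \cite{OT} removed the smallness assumption. Gavrus \cite{Gav} obtained global solutions for $s>5/6$, and recorded as open the question of whether the local theory extends to all $s$ above the scaling exponent $1/2$. Theorem \ref{ill} answers this in the negative. In the Lorenz gauge, Pecher \cite{Pec} allows $s>5/7$ if the curvature lies in the smaller space $H^{-1/7+}$. In that gauge there are also results for data in Fourier-Lebesgue spaces \cite{Pec2} or with angular regularity \cite{Hong}, and Hong \cite{Hong2} used Knapp examples to show failure of smoothness of the flow map.

The exponent $2/3$ arises as follows. A Knapp packet of frequency $n$ and unit $H^s$ norm carries a charge of size $n^{1-2s}$ along a tube of radius $n^{-1/2}$. In the temporal gauge, \eqref{gauss} integrates this charge in time into $\dv A$. The packet therefore leaves a trail of frequency $n^{1/2}$ and of $H^s$ norm $n^{1-3s/2}$. The trail is essentially pure gauge, and it is not present in the gauge of the next theorem.

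\begin{theorem}\label{coulomb}
There is an absolute constant $r<2/3$ such that the following holds. Given $s\ge r$ and $R>0$, there are $N,T>0$ such that every admissible datum of $\HH^s$ norm less than $R$ is gauge equivalent, by some $U\in1+H^{s+1}$, to the datum of a weak solution on $[-T,T]$ in the gauge
\begin{equation}\label{gauge}
1_{|D|\le N}A_0=0,\qquad 1_{|D|>N}\dv A=0 .
\end{equation}
The map from the datum to $(A,E,A_0)\in C_t(\HH^s\times H^s)$ is Lipschitz, and smooth data give classical solutions.
\end{theorem}

Our $r$ is very close to $2/3$. We do not settle whether well-posedness \emph{modulo gauge} holds for all $s>1/2$.

Below $3/4$, the potential generated by two high-frequency waves is too large to be treated by $X^{s,b}$ estimates alone. For the Maxwell-Klein-Gordon system in the Coulomb gauge, Machedon and Sterbenz \cite{MS} reached $s>1/2$ by finding a cancellation between the elliptic and hyperbolic parts of this potential. The same structure, combined with $L^1_tL^\infty_x$ bounds for low-frequency potentials, is central to the work \cite{KST,KrT} in $4+1$ dimensions. We use both ideas. Here we build the cancellation into the iteration, through a seminorm which measures how the pair $(A,A_0)$ acts on waves of higher frequency. The strategy of solving in a better gauge and then passing to the temporal gauge goes back to \cite{KM}; see also \cite{OT2}. That passage is the only step which needs $s\ge2/3$, and at the endpoint it rests on the $L^4_xL^2_t$ estimate of \cite{Tao}.

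\section{Notation}

We fix a sufficiently small absolute constant $\eps>0$ and set
$$r:=\tfrac23-\eps,\qquad b:=\tfrac12+\eps,\qquad \kappa:=110\eps,\qquad \gamma:=\tfrac1{50}.$$
An exponent $p+$ means $p+C\eps$ with $C$ absolute. Implicit constants may depend on $\g$, $\eps$ and Sobolev exponents, but not on frequencies or on $N$, $T$. The letter $c$ denotes a small positive constant.

Frequencies $\lambda,\mu,\nu,N\ge1$ are dyadic. The $P_\lambda$ are smooth Littlewood-Paley projections in $x$ with non-negative symbols, and $P_1$ contains the low frequencies. We write $\mu\ll\lambda$ if $\mu\le\lambda/C_0$ for a large absolute $C_0$, and $\mu\gtrsim\lambda$ otherwise. Mixed norms are abbreviated as $L^qL^p=L^q_tL^p_x$, and $L^2=L^2L^2$.

The spacetime Fourier transform is taken with respect to $e^{i(t\tau+x\cdot\xi)}$. We put
$$\|u\|_{X^\beta_\pm}:=\|\jb{\sigma}^\beta\hat u\|_{L^2},\qquad \sigma:=\tau\mp|\xi|,$$
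and call $\sigma$ the modulation. We abbreviate $X^\beta:=X^\beta_+$, $X_\pm:=X^b_\pm$ and $X:=X_+$. Recall that $X_\pm\subset C_tL^2_x\cap L^2$ and $L^1L^2\subset X^{-b}$. The operator $Q_{<d}$ is a smooth cutoff to $|\tau-|\xi||\le2d$, equal to one on $|\tau-|\xi||\le d$, and $Q_{\ge d}:=1-Q_{<d}$.

We let $u^\sharp$ be the function with Fourier transform $|\hat u|$; it has the same $L^2$ and $X^\beta_\pm$ norms as $u$. We say that $H$ \emph{dominates} $J$ if $|\hat J|\le\hat H$, and set
$$\alpha(J):=\|J\|_{X^{b-1}},\qquad \beta(J):=\inf\{\|H\|_{L^1L^\infty}:H\text{ dominates }J\}.$$

Fix a real $\chi\in C_c^\infty(\R_t)$ equal to one on $[-1,1]$, and let $IJ:=\chi(t)\int_0^te^{i(t-t')|D|}J(t')\,dt'$. For $\beta\in\{b,1\}$ we have the standard estimates \cite[\S2.6]{TaoBook}
\begin{equation}\label{linear}
\|\chi e^{it|D|}\phi\|_{X^1}\lesssim\|\phi\|_{L^2_x},\qquad \|IJ\|_{X^\beta}\lesssim\|J\|_{X^{\beta-1}},\qquad \|\chi u\|_{X^\beta}\lesssim\|u\|_{X^\beta}.
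\end{equation}
If $Y$ is a Banach space of functions of $t$, we set $\|u\|_{\BB^p(Y)}^2:=\sum_\lambda\lambda^{2p}\|P_\lambda u\|_{L^2_xY}^2$.

Finally, let $R_j$ be the multiplier with symbol $\xi_j/|\xi|$. For a divergence-free field $B$ and a function $B_0$, both of frequency $\mu\ge8$, we define the \emph{multiplier seminorm}
\begin{equation}\label{Mdef}
M(B,B_0):=\sup\Big|\iint(B_jR_ju-B_0u)\,\bar v\,dx\,dt\Big| .
\end{equation}
The supremum runs over all $\lambda'\gg\mu$ and all scalar $u,v$ of unit norm in $X$ with frequencies in $[\lambda'/8,8\lambda']$.

\section{Preliminary reductions}

In this section we reduce Theorems \ref{main} and \ref{coulomb} to the four estimates \eqref{est-g}--\eqref{est-A0}.

\subsection*{The reduced system}
Let $N$ be large and $0<T\le1$. Put
$$\Pi:=1_{|D|\le N},\qquad K:=(1-\Pi)\Delta^{-1},\qquad \PP:=1-\nabla K\dv .$$
Thus $\PP$ is the Leray projection above frequency $N$ and the identity below it, and \eqref{gauge} says that $\Pi A_0=0$ and $\PP A=A$. Write $E=E^\df+E^\cf$ with $E^\df:=\PP E$. In this gauge \eqref{ym}, \eqref{gauss} imply
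\begin{gather}
E^\cf=-\nabla K[A_j,E_j],\qquad A_0=K([A_j,E_j]-\dv[A,A_0]),\label{ell}\\
\partial_tA=E^\df+\PP[A,A_0],\qquad \partial_tE^\df=\PP\big((D_kF_{kj})_j-[A_0,E]\big).\label{hyp}
\end{gather}
Set $\Lambda:=\max(|D|,1)$ and $f:=\Lambda A-iE^\df$. Then \eqref{hyp} becomes $(\partial_t-i|D|)f=\mathcal Lf+\NN$. Here $\mathcal L$ is a real-linear multiplier of size $O(N^2)$ supported in $|\xi|\le N$, and, with $g_j:=[A_j,A]$,
\begin{equation}\label{NN}
\NN=\PP\big(-\Lambda[A_0,A]+i[A_0,E]-2i[A_j,\partial_jA]+i[A_j,\nabla A_j]-i[\dv A,A]-i[A_j,g_j]\big).
\end{equation}

Our unknown is the triple $\x=(f,E^\cf,A_0)$, subject to $\PP f=f$ and $\Pi A_0=0$. We regard each bracket in \eqref{ell}, \eqref{NN} as a bilinear form, with the first entry taken from $\x$ and the second from another triple $\y$, or from $g$. We decompose it into terms with input frequencies $\lambda_1,\lambda_2$ and output frequency $\mu$, and always write
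$$L:=\max(\lambda_1,\lambda_2,\mu),\qquad \nu:=\min(\lambda_1,\lambda_2,\mu).$$
Let $\NN^{\rm low}$ be the sum of the terms of $\NN$ with $\nu<8N$, and let $\NN^{\rm high}$ be the rest. We seek a fixed point of
$$\Phi(\x):=\big(\chi e^{it|D|}f(0)+I(1_{[-T,T]}\mathcal Lf),0,0\big)+\Phi^{\rm low}+\Phi^{\rm high},$$
where $f(0)$ is given, $\Phi^{\rm low}:=(I(1_{[-T,T]}\NN^{\rm low}),0,0)$, and
$$\Phi^{\rm high}:=\big(I\NN^{\rm high},\,-\chi\nabla K[A_j,E_j],\,\chi K([A_j,E_j]-\dv[A,A_0])\big).$$
A fixed point solves \eqref{ell}, \eqref{hyp} on $[-T,T]$.

\subsection*{The norms and the main estimates}
For functions of frequency $\lambda$ we define
\begin{gather*}
\|G\|_{\GG_\lambda}:=\lambda^{1/6-\kappa}\|G\|_{L^2}+\lambda^{r-1}\|G\|_{C_tL^2_x},\\
\|f\|_{\WW_\lambda}:=\lambda^{r-1}\|f\|_X,\qquad \|f\|_{\ZZ_\lambda}:=\lambda^{-1/3-\kappa}\|f\|_X+\|f\|_{\GG_\lambda},\\
\|\x\|_\lambda:=\|f\|_{\WW_\lambda+\ZZ_\lambda}+\|E^\cf\|_{\GG_\lambda}+\|\nabla A_0\|_{\GG_\lambda}+1_{\lambda\ge8N}\,\lambda^\gamma M(A,A_0).
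\end{gather*}
The space $\WW_\lambda$ holds the wave-like part of $f$. The space $\ZZ_\lambda$ holds the part with large modulation which is created by two waves of higher frequency. For $p\ge r$ we iterate in the norm
$$\|\x\|_{(p)}^2:=\sum_\lambda\lambda^{2(p-r)}\|P_\lambda\x\|_\lambda^2,$$
which controls $(A,E,A_0)$ in $C_t(\HH^p\times H^p)$.

Suppose that the two inputs have frequencies $\lambda_1,\lambda_2$ and norms $\|\cdot\|_{\lambda_1},\|\cdot\|_{\lambda_2}$ at most one (for an input $g$ we use the norm $\GG_{\lambda_2}$). We shall prove that
\begin{align}
\|P_\mu[A_j,A]\|_{\GG_\mu}&\lesssim L^{-1/6+},\label{est-g}\\
\|P_\mu\Phi^{\rm low}\|_\mu&\lesssim T^{1/2}N^2\min(\lambda_1,\lambda_2)^{-1/4},\label{est-low}\\
\|P_\mu\Phi^{\rm high}\|_\mu&\lesssim\max(N,\min(\lambda_1,\lambda_2))^{-\eps}.\label{est-high}
\end{align}
We shall also prove, for general inputs and $s\ge2/3$, that
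\begin{equation}\label{est-A0}
\Big\|\sum_{\mu\ge8N}P_\mu K([A_j,E_j]-\dv[A,A_0])\Big\|_{\BB^{s+1}(L^1_t)}\lesssim\|\x\|_{(s)}\|\y\|_{(s)} .
\end{equation}
We now deduce the theorems. Let $s\ge r$. We first take $N$ large in terms of $s,R$, and then $T$ small.

\subsection*{Step 1: the initial gauge}
This is a variant of the reduction in \cite[\S3]{Tao}. Since $s>1/2$, Sobolev multiplication gives, for $V=(1-\Pi)V$ and $p\ge s$,
\begin{align*}
\|VG\|_{H^p}&\lesssim N^{-c}(\|V\|_{H^{s+1}}\|G\|_{H^p}+\|V\|_{H^{p+1}}\|G\|_{H^s}),\\
\|VG\|_{H^{s-1}}&\lesssim N^{-c}\|V\|_{H^{s+1}}\|G\|_{H^{s-1}}.
\end{align*}
The gauge transformation $e^V$ sends $(a,e)$ to $(\tilde a,\tilde e)$ with $\tilde a=a-\nabla V+O(V,a)$. Here $O$ is an entire series in $\operatorname{ad}V$, without constant term, applied to $a$ and $\nabla V$. The condition $\PP\tilde a=\tilde a$ reads $V=K\dv(a+O(V,a))$. For large $N$ this is solved by contraction in a ball of radius $O(R)$ in $H^{s+1}$. If $a$ is smooth, the iterates stay bounded in $H^{s+4}$. We have $\|(\tilde a,\tilde e)\|_{\HH^s}\lesssim R$, and we set $f(0):=\Lambda\tilde a-i\PP\tilde e$.

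\subsection*{Step 2: the iteration}
The free wave in $\Phi$ has $(p)$-norm $O(\|f(0)\|_{H^{p-1}})$, by \eqref{linear} and Lemma \ref{Mlemma}(i) below. In every quadratic term, either the output frequency is comparable to the larger input frequency, or the two input frequencies are comparable and $\mu\lesssim\lambda_1$. So \eqref{est-g}--\eqref{est-high} can be summed, and give
$$\|\Phi(\x)\|_{(p)}\lesssim\|f(0)\|_{H^{p-1}}+(N^{-\eps/2}+T^{1/2}N^2)(1+\|\x\|_{(r)})^2\|\x\|_{(p)},$$
together with the corresponding bound for differences. Hence $\Phi$ is a contraction on a ball of radius $O(R)$ in the $(s)$-norm. For smooth data the iterates also stay bounded in the $(s+3)$-norm.

\subsection*{Step 3: recovering the full equation}
Let the data be smooth and admissible. On $[-T,T]$, \eqref{ell} and \eqref{hyp} give the first equation in \eqref{ym}, and show that $\Gamma:=D_jE_j$ satisfies $\Gamma=\Pi\Gamma$. Sobolev multiplication gives
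\begin{equation}\label{gain}
\|\nabla K[A_j,G_j]\|_{H^p}\lesssim N^{-c}\|A\|_{H^s}\|G\|_{H^p},\qquad p\in\{0,s-1\}.
\end{equation}
So the first equation in \eqref{ell} determines $E^\cf$ from $A$ and $E^\df$. In particular $E(0)=\tilde e$ and $E\in C^1_tL^2_x$.

Let $\Psi_j:=D_0E_j-D_kF_{kj}$. Then $\PP\Psi=0$, and commuting covariant derivatives gives $D_0\Gamma=D_j\Psi_j$. The high and low frequency parts of this identity are
$$\Psi=\nabla K([A_0,\Gamma]-[A_j,\Psi_j]),\qquad \partial_t\Gamma=\Pi([A_j,\Psi_j]-[A_0,\Gamma]).$$
By \eqref{gain}, the first gives $\|\Psi\|_{L^2_x}\lesssim\|A_0\|_{L^\infty_x}\|\Gamma\|_{L^2_x}$. Since $\Gamma(0)=0$, the second and Gronwall's inequality give $\Gamma=\Psi=0$. Thus \eqref{ym}, \eqref{gauss} hold.

\subsection*{Step 4: density of smooth admissible data}
(Compare the approximation result in \cite{Gav}.) Let $(a,e)$ be admissible, and take smooth $(a^n,e_0^n)\to(a,e)$ in $\HH^s$. Solve $e^n=\PP e_0^n-\nabla K[a^n_j,e^n_j]$ using \eqref{gain}. Then $e^n\to e$ in $H^{s-1}$, and $e^n$ is smooth because $\nabla K$ gains a derivative. The error $\Gamma^n:=\dv e^n+[a^n_j,e^n_j]$ has frequency at most $N$. It tends to zero in $\dot H^{-1}$, because the Fourier transform of $[a^n_j,e^n_j]-[a_j,e_j]$ tends to zero uniformly on $|\xi|\le N$.

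Let $D_a^*$ be the formal adjoint of $\zeta\mapsto\dv\zeta+[a_j,\zeta_j]$, for any inner product on $\g$. As a map $\dot H^1\to L^2$, it is a compact perturbation of $-\nabla$ and depends continuously on $a\in L^3$. It is also injective. Indeed, if $D_a^*\psi=0$, then $w:=\min(|\psi|,\delta)$ satisfies
$$\|\nabla w\|_{L^2}\lesssim\|a1_{0<|\psi|<\delta}\|_{L^3}\|\nabla w\|_{L^2},$$
which forces $w=0$ for small $\delta$. Hence $\|D^*_{a^n}\psi\|_{L^2}\ge c\|\nabla\psi\|_{L^2}$ for large $n$, with $c=c(a)$.

By Lax-Milgram there is $\psi^n\to0$ in $\dot H^1$ such that $\zeta^n:=D_{a^n}^*\psi^n$ solves $\dv\zeta^n+[a^n_j,\zeta^n_j]=-\Gamma^n$. Since $s>1/2$, each step of the elliptic bootstrap gains a fixed amount of regularity. So $\zeta^n$ is smooth and tends to zero in $H^{s-1}$. The data $(a^n,e^n+\zeta^n)$ are smooth, admissible, and converge to $(a,e)$.

The fixed points in Steps 1 and 2 are Lipschitz in the data. Passing to the limit in the equations therefore proves Theorem \ref{coulomb}.

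\subsection*{Step 5: return to the temporal gauge}
Now let $s\ge2/3$, and work on $[-T,T]$. We use \eqref{est-A0} for $\mu\ge8N$, and the bound $\|u\|_{L^2_xL^1_t}\le2T\|u\|_{L^\infty L^2}$ for $\mu<8N$. With Bernstein's inequality, these give
$$\|A_0\|_{\BB^{s+1}(L^1_t)}\lesssim_R1,\qquad \|A_0\|_{L^\infty_xL^1_t}\lesssim_RN^{-1/6}+TN^{s+2}.$$
Let $\mathcal TW:=\int_0^tWA_0\,dt'$. The paraproduct decomposition in $x$ gives
$$\|\mathcal TW\|_{\BB^{s+1}(C_t)}\lesssim\|W\|_{L^\infty}\|A_0\|_{\BB^{s+1}(L^1_t)}+\|W\|_{\BB^{s+1}(C_t)}\|A_0\|_{L^\infty_xL^1_t},$$
and clearly $\|\mathcal TW\|_{L^\infty}\lesssim\|W\|_{L^\infty}\|A_0\|_{L^\infty_xL^1_t}$. So $\mathcal T$ has norm at most $1/2$ for the norm $\|W\|_{L^\infty}+\delta\|W\|_{\BB^{s+1}(C_t)}$, where $\delta=\delta(s,R)$ is small. Hence $\partial_tU_1=U_1A_0$, $U_1(0)=1$ has a solution with $U_1-1\in\BB^{s+1}(C_t)\subset C_tH^{s+1}$. The same argument applies to $U_1^{-1}$.

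Put $U:=e^{-V}U_1$ and
$$S(a,e):=\big(UAU^{-1}-(\nabla U)U^{-1},\ UEU^{-1}\big).$$
This lies in $C_t\HH^s$, because $H^{s+1}$ multiplies $H^s$ and $H^{s-1}$. The construction of $S$ makes no use of \eqref{gauss}. It consists of bounded multilinear maps, entire series and uniform contractions, so $S$ is smooth with bounded derivatives.

For smooth admissible data we have $A_0\in C_tH^{s+3}$, hence $U-1\in C^1_tH^{s+3}$. Then $S(a,e)$ is a solution in the temporal gauge with data $(a,e)$, whose potential and curvature lie in $C_tH^2$. It is therefore the unique smooth solution. Step 4 and continuity complete the proof of Theorem \ref{main}.

\section{Strichartz and null form estimates}

\begin{lemma}\label{strich}
Let $u,v$ have norm at most one in $X_\pm$, with independent signs.
\begin{itemize}
\item[(i)] If $u$ has frequency $\lambda$ and spatial Fourier support in a cube of side $\mu\lesssim\lambda$, then
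$$\|u\|_{L^2L^\infty}\lesssim\mu^{1/2}\lambda^{1/2+\eps},\qquad \|u\|_{L^4_xL^2_t}\lesssim\min(\mu,\lambda^{1/2})^{1/2}.$$
\item[(ii)] If $u,v$ have frequencies $\sim\lambda$, then
$$\|P_\mu(uv)\|_{L^2}\lesssim\mu^{1/2}\min(\mu,\lambda^{1/2+\eps}),\qquad \|P_\mu(uv)\|_{L^2_xL^1_t}\lesssim\min(\mu,\lambda^{1/2}).$$
\item[(iii)] If $u$ has frequency $\nu$, then $\|uv\|_{L^2_xL^1_t}\lesssim\nu^{1/2+\eps}$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $u=\sum_{k\in\mathbb Z}u_k$, where $u_k$ has modulation within one of $k$. Then $\sum_k\|u_k\|_{L^2}\lesssim1$.

(i) The first bound is the improved Strichartz estimate of Klainerman and Tataru \cite{KT}, with a loss at the endpoint. It suffices to treat $u_0$. By stationary phase, a smooth cutoff to its Fourier support has kernel $O(\mu^3\jb t^{-2}\jb{\mu^2t/\lambda}^{-1})$. This has $L^1L^\infty$ norm $O(\mu\lambda\log(2+\lambda))$, and we conclude by $TT^*$.

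Plancherel in $t$ and Cauchy-Schwarz in $\xi$ give $\|u\|_{L^\infty_xL^2_t}\lesssim\mu$. Interpolating with $L^2$ gives $\|u\|_{L^4_xL^2_t}\lesssim\mu^{1/2}$. The bound $\lambda^{1/4}$ follows from \cite[Proposition 4.1]{Tao}, which states that $\|u\|_{L^4_xL^2_t}\lesssim\|\jb\xi^{1/4}\jb{|\tau|-|\xi|}^b\hat u\|_{L^2}$ for $b>1/2$.

(ii) Split $u,v$ into cubes of side $\mu$. Each cube of $u$ interacts with $O(1)$ cubes of $v$. Apply (i) and H\"older, and sum by Cauchy-Schwarz. The bound $\mu^{3/2}$ comes from $uv\in L^2L^1$ and Bernstein's inequality.

(iii) Write $x=(x_1,x')$. By symmetry we may assume $|\xi_1|\ge|\xi|/2$ on the Fourier support of $v$. Cauchy-Schwarz in $\xi_1$ then gives $\|v\|_{L^\infty_{x_1}L^2_{x',t}}\lesssim1$. So it suffices to bound $u_k$ in $L^2_{x_1}L^\infty_{x'}L^2_t$ by $\nu^{1/2+\eps}\|u_k\|_{L^2}$. By Plancherel in $t$ and Minkowski's inequality we may fix $\tau$. The frequency $\xi$ then lies in a shell of thickness $O(1)$ and radius $O(\nu)$. A smooth cutoff to this shell has kernel $O(\nu^2\jb{\nu x}^{-1}\jb x^{-2})$, whose $L^1_{x_1}L^\infty_{x'}$ norm is $O(\nu\log(2+\nu))$. We conclude by $TT^*$.
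\end{proof}

Next let $u_1$ have frequency $\nu\ge8$, and let $u_2,u_3$ have frequencies $\sim\lambda\gtrsim\nu$. We write
$$[m]:=\int m\,|\hat u_1(\tau_1,\eta_1)\hat u_2(\tau_2,\eta_2)\hat u_3(\tau_3,\eta_3)|,$$
the integral being over $\sum\tau_k=0$, $\sum\eta_k=0$. Let $\sigma_k$ be the three modulations, with arbitrary signs, and let $\theta$ be the sine of the angle between $\eta_1$ and $\eta_2$.

\begin{lemma}
If $u_2,u_3$ have norm at most one in $X_\pm$, then
\begin{align}
[\theta\,1_{\nu\theta^2\lesssim\jb{\sigma_2}+\jb{\sigma_3}}]&\lesssim\nu^{1/2+\eps}\|u_1\|_{X_\pm},\label{near}\\
[\theta]&\lesssim\min\big(\nu^{1/2+\eps}\|u_1\|_{X^1_\pm},\ \lambda^{1/2+\eps}\|u_1\|_{X_\pm}\big),\label{null}\\
\Big[\min\Big(1,\frac{\jb{\sigma_2}+\jb{\sigma_3}}{\nu\theta^2}\Big)\Big]&\lesssim\nu^{1+\eps}\|u_1\|_{L^2}.\label{nearA0}
\end{align}
\end{lemma}

\begin{proof}
We first note that
\begin{equation}\label{sector}
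[1_{\theta\lesssim\theta_0}]\lesssim\nu^{3/2}\theta_0\|u_1\|_{L^2}\|u_2\|_{L^2}\|u_3\|_{X_\pm},
\end{equation}
and likewise with $u_2,u_3$ interchanged. Indeed, restrict the direction of $\eta_2$ to a cap of radius $\theta_0$. Then $\eta_1,\eta_3$ lie in the double cone over an enlargement of this cap. Put the piece of $u_1^\sharp$ in $L^2L^\infty$ by Bernstein's inequality, and sum over caps by Cauchy-Schwarz in $u_2,u_3$.

For \eqref{near}, use $\theta\lesssim\nu^{-1/2}(\jb{\sigma_2}^{1/2}+\jb{\sigma_3}^{1/2})$ and put $u_1^\sharp$ in $L^2L^\infty$.

The law of cosines gives $|\pm|\eta_1|\pm|\eta_2|\pm|\eta_3||\gtrsim\nu\theta^2$. So outside the region of \eqref{near} we have $|\sigma_1|\gtrsim\nu\theta^2\gtrsim1$. There, \eqref{sector} bounds each dyadic range of $\theta$ by $\theta(\nu\theta^2)^{-1}\nu^{3/2}\theta\|u_1\|_{X^1_\pm}$, and there are $O(\log\nu)$ ranges. Alternatively, use $\theta\lesssim(|\sigma_1|/\nu)^{1/2}$ and Lemma \ref{strich}(ii). This proves \eqref{null}.

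For \eqref{nearA0}, split into the range $\theta\lesssim\theta_0=\nu^{-1/2}$ and the dyadic ranges $\theta\sim\theta_0>\nu^{-1/2}$. On each, the weight is $O(\nu^{-1/2}\theta_0^{-1}(\jb{\sigma_2}^{1/2}+\jb{\sigma_3}^{1/2}))$, and we apply \eqref{sector}.
\end{proof}

\section{The multiplier seminorm}\label{M-sec}

In \eqref{Mdef}, let $(\tau,\xi)$ be the frequency of $(B,B_0)$. Let $\eta$ be the spatial frequency of $u$, and let $\sigma_u,\sigma_v$ be the modulations of $u,v$. Put $\omega:=\eta/|\eta|$ and $\theta:=|P_\xi\omega|$, where $P_\xi$ is the orthogonal projection to $\xi^\perp$. The symbol in \eqref{Mdef} is $\omega\cdot\hat B-\hat B_0$, and $|\omega\cdot\hat B|\le\theta|\hat B|$.

The \emph{far region} is the set where $\jb{\sigma_u}+\jb{\sigma_v}\le c_0\mu\theta^2$, with $c_0$ a small absolute constant. The \emph{near region} is its complement. We have
$$\tau=|\eta+\xi|-|\eta|+\sigma_v-\sigma_u=\omega\cdot\xi+O(\mu^2\theta^2/\lambda'+|\sigma_u|+|\sigma_v|).$$
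So in the far region
\begin{equation}\label{far}
|\xi|^2-\tau^2=|\xi|^2\theta^2(1+O(\delta)),\qquad \delta:=\frac\mu{\lambda'}+\frac{\jb{\sigma_u}+\jb{\sigma_v}}{\mu\theta^2},
\end{equation}
and $\delta$ is small. In particular $|\xi|-|\tau|\sim\mu\theta^2$ is large there.

For $d\ge1$ we shall use the identity
\begin{equation}\label{split}
IJ=IQ_{<d}J-\chi e^{it|D|}h(0)+\chi h,\qquad h:=(\partial_t-i|D|)^{-1}Q_{\ge d}J .
\end{equation}

\begin{lemma}\label{Mlemma}
Let $B,B_0,J$ have frequency $\mu\ge8$, with $B,J$ divergence-free.
\begin{itemize}
\item[(i)] We have $M(B,0)\lesssim\mu^{1/2+\eps}\|B\|_{X^1_\pm}$, $M(0,B_0)\lesssim\beta(B_0)$ and $M(\chi B,\chi B_0)\lesssim M(B,B_0)$.
\item[(ii)] We have $M(|D|^{-1}\re IJ,0)\lesssim\mu^{-1/2+\eps}\alpha(J)+\mu^{-1+\eps}(\alpha(J)\beta(J))^{1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
The three claims in (i) follow respectively from \eqref{null}, from $u^\sharp,v^\sharp\in L^\infty L^2$, and from \eqref{linear}.

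For (ii) we use \eqref{split}. We have $\|h\|_X\lesssim\alpha$. So the first two terms have $X^1$ norm $O(d^{1/2}\alpha)$, and by (i) they contribute $O(\mu^{-1/2+\eps}d^{1/2}\alpha)$. In the third term we discard $\chi$, again by (i). The near region contributes $O(\mu^{-1/2+\eps}\alpha)$ by \eqref{near}. In the far region $\theta\lesssim(|\sigma|/\mu)^{1/2}$, where $\sigma$ is the modulation of $h$. Thus $\theta|\hat h|/\mu\lesssim\mu^{-3/2}d^{-1/2}|\hat J|$, and similarly for $\bar h$. This region therefore contributes $O(\mu^{-3/2}d^{-1/2}\beta)$. Now take $d=\max(1,\beta/(\mu\alpha))$.
\end{proof}

\section{Cubic and low-frequency terms: Proof of \eqref{est-g}, \eqref{est-low}}

We first record what we know about an input of frequency $\lambda$ and norm at most one. Split $f=f^w+f^z$ with $\|f^w\|_{\WW_\lambda}+\|f^z\|_{\ZZ_\lambda}\lesssim1$. We may assume that both pieces are fixed by $\PP$ and have the spatial Fourier support of $P_\lambda$. We may also assume that $f^w$ has modulation at most $\lambda/10$, since the rest of $f^w$ is bounded in $\ZZ_\lambda$. Accordingly we write $A=A^w+A^z$ and $E^\df=E^w+E^z$.

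Each of $A^w,A^z$ is a sum of two functions of norm $O(\lambda^{-2/3+})$ in $X_+$ and $X_-$. Each of the \emph{regular} factors $G\in\{f^z,E^\cf,\nabla A_0,g\}$ obeys
\begin{equation}\label{Gb}
\|G\|_{L^\infty L^2}\lesssim\lambda^{1-r},\qquad \|G\|_{L^2}\lesssim\lambda^{-1/6+}.
\end{equation}
By Lemma \ref{strich}(i) or Bernstein's inequality, each of $B\in\{A^w,A^z,A_0,\lambda^{-1}E^w,\lambda^{-1}G\}$ obeys
\begin{equation}\label{Bb}
\|B\|_{L^\infty L^2}\lesssim\lambda^{-r},\quad \|B\|_{L^2}\lesssim\lambda^{-2/3+},\quad \Big(\sum_{\mathcal C}\|P_{\mathcal C}B\|_{L^2L^\infty}^2\Big)^{1/2}\lesssim\mu^{1/2}\lambda^{-1/6+}.
\end{equation}
Here $\mathcal C$ runs over a tiling of frequency space by cubes of any side $\mu\lesssim\lambda$. In particular $\|B\|_{L^2L^\infty}\lesssim\lambda^{1/3+}$. The bounds with $L^2$ in time also hold for $G^\sharp$ and $B^\sharp$.

Every dyadic term $J$ of \eqref{NN}, $[A_j,E_j]$ or $\dv[A,A_0]$ is a product of two factors obeying \eqref{Bb}, times a multiplier of size $O(L)$. By H\"older and Bernstein,
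\begin{gather}
\|J\|_{L^\infty L^2}\lesssim\nu^{3/2}L(\lambda_1\lambda_2)^{-r}\lesssim\mu^{2-r}L^{-1/6+},\qquad \|J\|_{L^2}\lesssim L^{2/3+},\label{crude}\\
\beta(J)\lesssim\nu^{1/3+}L^{4/3+}\quad\text{if }\mu\sim L.\label{crudebeta}
\end{gather}

The term $P_\mu[A_j,A]$ has no derivative, so \eqref{crude} holds for it with an extra factor $L^{-1}$. This gives \eqref{est-g}, except for the $L^2$ bound when $\mu\ll L$. In that case Lemma \ref{strich}(ii) gives $\mu^{1/2}L^{-5/6+}\lesssim\mu^{-1/6}L^{-1/6+}$, as required.

If $\nu<8N$, the first bound in \eqref{crude} gives $\mu^{r-1}\|J\|_{L^\infty L^2}\lesssim N^2\min(\lambda_1,\lambda_2)^{-1/4}$. By \eqref{linear},
$$\|I(1_{[-T,T]}J)\|_{X^1}\lesssim T^{1/2}\|J\|_{L^\infty L^2}.$$
This controls the $\WW_\mu$ norm and, by Lemma \ref{Mlemma}(i), the multiplier seminorm. So \eqref{est-low} follows.

\section{Smoothing interactions: Proof of \eqref{est-high}, first part}\label{smooth-sec}

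In $\NN^{\rm high}$ all three frequencies are at least $8N$. So $\Lambda=|D|$, the inputs $A$ are divergence-free, and $\PP$ is the Leray projection. Let $\eta_1,\eta_2$ be the input frequencies and $\xi=\eta_1+\eta_2$. The symbols of $[A_j,\partial_jA]$ and $\PP[A_j,\nabla A_j]$ are
$$O(|\eta_1\wedge\eta_2|/|\eta_1|)\qquad\text{and}\qquad O(|\eta_1\wedge\eta_2|/|\xi|)$$
respectively; this is the null structure of \cite{KM}. We have $|\eta_1\wedge\eta_2|\sim\nu L\theta$, with $\theta$ as in \eqref{null}. We distinguish three types of terms.

\begin{itemize}
\item[(I)] Terms dominated by a multiple of $P_\mu(B^\sharp G^\sharp)$, with $B$ as in \eqref{Bb} and $G$ as in \eqref{Gb}.
\item[(II)] Terms in which both inputs are $A$ and the symbol is $O(\nu\theta)$.
\item[(III)] The terms $\PP P_\mu[A_j,R_j\overline{f^w}]$ with $\lambda_1\ll\lambda_2$.
\end{itemize}

The term $[A_j,\partial_jA]$ has type II unless $\lambda_1\ll\lambda_2$, and $\PP[A_j,\nabla A_j]$ has type II unless $\mu\ll L$. The term $[A_j,g_j]$ has type I. So do the two terms containing $A_0$ when $\lambda_1\gtrsim\lambda_2$, since the derivative can then be placed on $A_0$. Among the remaining terms, we get type I whenever an input of frequency $\sim L$ is replaced by $A^z$, $E^z$ or $E^\cf$.

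For $\lambda_1\ll\lambda_2$ this leaves $-|D|[A_0,A^w]+i[A_0,E^w]-2i[A_j,\partial_jA^w]$. Substitute $A^w=\frac12|D|^{-1}(f^w+\overline{f^w})$ and $E^w=\frac i2(f^w-\overline{f^w})$, and use $|\xi|/|\eta_2|=1+O(\nu/L)$. The error has type I, with $G=\nabla A_0$. Apart from it we obtain a term of type III and the \emph{low-high term}
\begin{equation}\label{LH}
\PP P_\mu\big([A_j,R_jf^w]-[A_0,f^w]\big),\qquad \lambda_1\ll\lambda_2 .
\end{equation}
For $\mu\ll L$ we are left with the first of the two \emph{high-high terms}
\begin{equation}\label{HH}
i\PP P_\mu[A^w_j,\nabla A^w_j],\qquad P_\mu[A^w_j,E^w_j],\qquad \mu\ll L.
\end{equation}
The second occurs in \eqref{ell}. We treat \eqref{LH} and \eqref{HH} in the next two sections, and everything else here.

We claim that every term $J$ of type I, II or III obeys
\begin{equation}\label{smoothing}
\alpha(J)\lesssim\mu^{1/3}L^{-1/12+},\qquad \beta(J)\lesssim\mu^2L^{-1/3+}.
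\end{equation}
Granting this, \eqref{linear} and Lemma \ref{Mlemma}(ii) show that $J$ contributes $O(\mu^\gamma L^{-1/24+})$ to \eqref{est-high}, which is acceptable.

The bound for $\beta$ is \eqref{crudebeta} when $\mu\sim L$. When $\mu\ll L$ we split into cubes of side $\mu$ and put both factors in $L^2L^\infty$. This gives $\mu^{1/2}L^{-1/6+}\cdot\mu^{3/2}L^{-1/6+}$ for type I, and $\mu(\mu^{1/2}L^{-1/6+})^2$ for type II.

For $\alpha$ it suffices to estimate the $X^{-b}$ norm, because interpolation with the $L^2$ bound in \eqref{crude} costs only $L^{0+}$.

\emph{Type I.} We show that
\begin{equation}\label{typeI}
\|P_\mu(BG)\|_{L^1L^2}+\|P_\mu(B^\sharp G^\sharp)\|_{L^1L^2}\lesssim\mu^{1/3}L^{-1/9+}.
\end{equation}
Let $\lambda$ be the frequency of $G$. Putting $B$ in $L^2L^\infty$ and $G$ in $L^2$ gives $L^{1/3+}\lambda^{-1/6}$, which suffices if $\lambda\sim\mu\sim L$. If $\lambda\ll L$, the opposite choice gives $L^{-2/3+}\lambda^{4/3}$, and the smaller of these two bounds is $O(L^{2/9+})$. If $\mu\ll L$, splitting into cubes gives $\mu^{1/2}L^{-1/3+}\lesssim\mu^{1/3}L^{-1/6+}$.

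\emph{Type II.} By duality and the second bound in \eqref{null},
$$\|J\|_{X^{-b}}\lesssim\nu L^{1/2+}(\lambda_1\lambda_2)^{-2/3}\lesssim\mu^{1/3}L^{-1/6+}.$$

\emph{Type III.} Pair $J$ with $v$ of unit norm in $X$. Since $\overline{f^w}\in X_-$, one of the three modulations is $\gtrsim L$. If it belongs to $v$ or $\overline{f^w}$, we put $A^\sharp$ in $L^2L^\infty$ and get $L^{1/3+}L^{-1/2}\nu^{1/3}\lesssim L^{1/6+}$. If it belongs to $A$, Lemma \ref{strich}(ii) gives
$$L^{1/3+}L^{-1/2}\nu^{-2/3}\nu^{1/2}\min(\nu,L^{1/2})\lesssim L^{1/4+}.$$
This proves \eqref{smoothing}.

\emph{Elliptic terms.} Let $\varrho$ be a dyadic term of $[A_j,E_j]$ or $\dv[A,A_0]$ other than the one in \eqref{HH}. If $\mu\sim L$ we use \eqref{crude} and \eqref{crudebeta}. If $\mu\ll L$ then $\varrho$ has type I, and $\|\varrho\|_{L^2}\lesssim\mu^{3/2}L^{-5/6+}$ by Bernstein's inequality from $L^2L^1$. In both cases
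$$\|\varrho\|_{L^\infty L^2}\lesssim\mu^{2-r}L^{-1/6+},\qquad \|\varrho\|_{L^2}\lesssim\mu^{5/6}L^{-1/6+},\qquad \beta(\varrho)\lesssim\mu^2L^{-1/3+}.$$
Hence $\|\nabla K\varrho\|_{\GG_\mu}\lesssim L^{-1/6+}$ and, for $\mu\ge8N$, $M(0,\chi K\varrho)\lesssim L^{-1/3+}$. This is acceptable, since $K\varrho$ vanishes unless $L\gtrsim N$.

\section{Low-high interactions: Proof of \eqref{est-high}, second part}

Let $J$ be the term \eqref{LH}, so that $\nu=\lambda_1\ge8N$ and $\mu\sim L$. By the definition of $M$, applied to each component,
$$\|J\|_{X^{-b}}\lesssim M(A,A_0)\|f^w\|_X\lesssim\nu^{-\gamma}L^{1-r}.$$
We also have $\|J\|_{L^2}\lesssim\nu L^{1-r}$, by putting $A,A_0$ in $L^\infty$. Interpolating gives $\alpha(J)\lesssim\nu^{-\gamma+}L^{1-r}$, with no loss in $L$. So $\|IJ\|_{\WW_\mu}\lesssim\nu^{-\gamma+}$, which is acceptable.

To recover the multiplier seminorm we need a second bound on $\alpha$. Apply \eqref{null} to the term containing $A$. For the other term, use Lemma \ref{strich}(ii) and $\|A_0\|_{L^2}\lesssim\nu^{-7/6+}$. Both give $L^{5/6+}\nu^{-2/3}$. The geometric mean of our two bounds is $\alpha(J)\lesssim L^{7/12+}\nu^{-1/3}$, so $\alpha(J)\beta(J)\lesssim L^{23/12+}$ by \eqref{crudebeta}. Lemma \ref{Mlemma}(ii) now gives $M(|D|^{-1}\re IJ,0)\lesssim L^{-1/24+}$, which is acceptable.

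\section{High-high interactions: Proof of \eqref{est-high}, last part}

Write the two terms in \eqref{HH} as $J=i\PP J'$ and $\varrho$, where $J':=P_\mu[A^w_j,\nabla A^w_j]$. For each input put $w:=\frac12|D|^{-1}f^w$. Then
$$A^w=w+\bar w,\qquad E^w=i|D|(w-\bar w),\qquad \|w\|_X\lesssim L^{-r}.$$
Up to a constant, $J$ and $\varrho$ are dominated by $\varrho^*:=L\sum P_\mu(u_1^\sharp u_2^\sharp)$, where $u_1,u_2$ run over the components of $w$ and $\bar w$ for the two inputs. Here we must follow the multiples of $\eps$. Since $1-2r=-\frac13+2\eps$, Lemma \ref{strich}(ii) gives
\begin{equation}\label{rho}
\|\varrho^*\|_{L^2}\lesssim L^{-1/3+3\eps}\mu^{1/2}\min(\mu,L^{1/2})\lesssim L^{-\eps}\mu^{5/6+8\eps}.
\end{equation}
Together with \eqref{crude}, this shows that $\|\nabla K\varrho\|_{\GG_\mu}\lesssim L^{-\eps}$. From now on $\mu\ge8N$.

\subsection*{The norm of $IJ$}
Use \eqref{split} with $d:=\mu^{1-100\eps}$. The symbol of $J$ is $O(L\theta)$. Apply \eqref{null}, with $u_1$ a dual function of modulation $O(d)$, to get
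\begin{align*}
\alpha(Q_{<d}J)&\lesssim L^{-1/3+5\eps}\min((\mu d)^{1/2},L^{1/2})\\
&\lesssim L^{-\eps}(\mu d)^{1/6+6\eps}\lesssim L^{-\eps}\mu^{1/3}.
\end{align*}
So $\|IQ_{<d}J\|_{\WW_\mu}\lesssim L^{-\eps}$. By \eqref{rho},
$$\|h\|_{L^2}\lesssim L^{-\eps}\mu^{-1/6+108\eps},\qquad \|h\|_X\lesssim L^{-\eps}\mu^{1/3+59\eps}.$$
Moreover $h$ is the convolution in time of $J$ with $k(t)e^{it|D|}$, where $\|k\|_{L^1}\lesssim1/d$. So \eqref{crude} gives $\|h\|_{C_tL^2_x}\lesssim\mu^{1-r}L^{-1/6+}$. Since $\kappa=110\eps$, we conclude that
$$\|\chi h\|_{\ZZ_\mu}+\|\chi e^{it|D|}h(0)\|_{\WW_\mu}\lesssim L^{-\eps}.$$
The same computation shows that $\alpha(J)\lesssim L^{-\eps}\mu^{1/3+}$.

\subsection*{The cancellation}
It remains to estimate $M(|D|^{-1}\re IJ,\chi\Delta^{-1}\varrho)$, and here the two entries must be kept together. Use \eqref{split} again, now with $d=1$. As in Lemma \ref{Mlemma}, the first two terms contribute $O(\mu^{-1/2+\eps}\alpha(J))$, and we may discard $\chi$ in the third. We are left with
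$$B:=|D|^{-1}\re h,\qquad B_0:=\Delta^{-1}\varrho .$$
We use the notation of Section \ref{M-sec}. By \eqref{near} and \eqref{nearA0}, the near region contributes
\begin{equation}\label{ok}
O\big(\mu^{-1/2+\eps}\alpha(J)+\mu^{-1+\eps}\|\varrho^*\|_{L^2}\big)=O(L^{-\eps}\mu^{-1/6+}).
\end{equation}

In the far region, $Q_{\ge1}$ has no effect on either $h$ or $\bar h$. Since $J'$ is real, we obtain
$$\hat B=-\frac{P_\xi\hat J'}{|\xi|^2-\tau^2},\qquad \hat B_0=-\frac{\hat\varrho}{|\xi|^2}.$$
Also $|\tau|\le|\xi|$ there. Products of the form $ww$ or $\bar w\bar w$ have $|\tau|\gtrsim L$, so they do not contribute. The other products have the form $u_1\bar u_2$ with $u_1,u_2\in X$. Let $\eta_1,\eta_2$ now denote the spatial frequencies of $u_1,u_2$, so that $\xi=\eta_1-\eta_2$.

On such a product, the symbol of $J'$ is $\varpi$ times the symbol of $\varrho$. Here $\varpi=\eta_1/|\eta_1|$ if the second entry of the bracket is $u_1$, and $\varpi=\eta_2/|\eta_2|$ if it is $\bar u_2$. Put $\varphi:=|\omega-\varpi|$, so that $\omega\cdot P_\xi\varpi=\theta^2+O(\theta\varphi)$. By \eqref{far}, the symbol of $\omega\cdot\hat B-\hat B_0$ is the symbol of $\varrho$ times
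\begin{equation}\label{cancel}
\frac1{|\xi|^2}-\frac{\omega\cdot P_\xi\varpi}{|\xi|^2-\tau^2}=O\Big(\frac\delta{\mu^2}+\frac\varphi{\mu^2\theta}\Big).
\end{equation}
This is the cancellation of \cite{MS}.

The term $\delta/\mu^2$ contributes no more than \eqref{ok}. For the part of $\delta$ involving modulations this follows from \eqref{nearA0}. For the part $\mu/\lambda'$ it follows from Lemma \ref{strich}(ii), because $(\mu/\lambda')\mu^{1/2}(\lambda')^{1/2+\eps}\lesssim\mu^{1+\eps}$. By the next lemma, the other term in \eqref{cancel} contributes $O(L^{1-2r+})=O(L^{-1/3+})$. After multiplication by $\mu^\gamma$ all these bounds are $O(L^{-\eps})$, so the lemma completes the proof of \eqref{est-high}.

\begin{lemma}
Let $u_1,u_2,u,v$ have norm at most one in $X$. Suppose that $u_1,u_2$ have frequencies $\sim L\gg\mu$, and that $u,v$ have frequencies $\sim\lambda'\gg\mu$. Then
$$\int1_{|\xi|\sim\mu}\,1_{\theta\gtrsim\mu^{-1/2}}\,\frac\varphi{\mu^2\theta}\,|\hat u_1\hat u_2\hat u\hat v|\lesssim L^{0+},$$
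where the spacetime frequencies of $u_1$ and $u$ have the same sum as those of $u_2$ and $v$.
\end{lemma}

\begin{proof}
At the cost of a factor $\log\mu$ we fix the dyadic size of $\theta$. Restrict $\omega$ to a cap of radius $\theta$. Then $\xi$ lies in a centered box of dimensions $\sim\mu\times\mu\theta\times\mu\theta$, whose long side points toward the cap. Tile $\R^3$ by translates of this box, and restrict $\eta_1,\eta$ to tiles $\mathcal R_1,\mathcal R$. Then $u_2$ and $v$ are restricted to bounded dilates $C\mathcal R_1$ and $C\mathcal R$, and the direction of $v$ is restricted to a bounded dilate of the cap. By Cauchy-Schwarz we may sum over $\mathcal R_1$ using $u_1,u_2$, and over the cap and $\mathcal R$ using $u,v$. So it suffices to treat a single piece. This is at most the supremum of $\varphi/(\mu^2\theta)$ on the piece times
\begin{equation}\label{pairs}
\|u_1^\sharp u^\sharp\|_{L^2}\|u_2^\sharp v^\sharp\|_{L^2}.
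\end{equation}

Let $\varpi_0,\omega_0$ be the directions of the centers of $\mathcal R_1,\mathcal R$. Put $\varphi_0:=|\varpi_0-\omega_0|$ and $m:=\min(L,\lambda')$. Directions vary by $O(\mu\theta/\lambda')$ on $C\mathcal R$ and by $O(\mu(\theta+\varphi_0)/L)$ on $C\mathcal R_1$. Let $C_1$ be a large constant.

If $\varphi_0\le C_1\mu\theta/m$, then $\varphi/(\mu^2\theta)\lesssim1/(\mu m)$. In each product in \eqref{pairs}, put the factor of frequency $\sim m$ in $L^2L^\infty$. By Lemma \ref{strich}(i), \eqref{pairs} is $O(\mu m^{1+2\eps})$, as required.

If $\varphi_0>C_1\mu\theta/m$, then the directions vary by at most $\varphi_0/10$, and $\varphi\lesssim\varphi_0$. For fixed $\zeta$, consider the function $\eta_1\mapsto|\eta_1|+|\zeta-\eta_1|$ on the convex set $C\mathcal R_1\cap(\zeta-C\mathcal R)$. Its derivative in the direction of $\varpi_0-\omega_0$ is at least $\varphi_0/2$. Every planar projection of a tile has area $O(\mu^2\theta)$. Hence
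$$\sup_{\tau',\zeta}\int_{C\mathcal R_1\cap(\zeta-C\mathcal R)}\delta_0\big(\tau'-|\eta_1|-|\zeta-\eta_1|\big)\,d\eta_1\lesssim\frac{\mu^2\theta}{\varphi_0},$$
where $\delta_0$ is the Dirac mass. By Cauchy-Schwarz, the product of two free waves with these Fourier supports and unit $L^2$ data has $L^2$ norm $O((\mu^2\theta/\varphi_0)^{1/2})$. The same holds for functions in $X$, by integrating over modulations. So \eqref{pairs} is $O(\mu^2\theta/\varphi_0)$, as required.
\end{proof}

\section{The time integral of $A_0$: Proof of \eqref{est-A0}}

For $\mu\ge8N$, the operator $KP_\mu$ has a kernel of $L^1$ norm $O(\mu^{-2})$. So a dyadic term $\varrho$ with inputs of unit norm can be summed as in Step 2, provided that
\begin{equation}\label{want}
\|\varrho\|_{L^2_xL^1_t}\lesssim\mu^{1-r}\min(\lambda_1,\lambda_2)^{-c}.
\end{equation}
Since $L^1_tL^2_x\subset L^2_xL^1_t$, \eqref{typeI} gives \eqref{want} for every product $BG$. This covers $[A_j,E^\cf_j]$, $[A_j,E^z_j]$, and $[A^z_j,E^w_j]$ when $\mu\ll L$. It also covers
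$$\dv[A,A_0]=[A_j,\partial_jA_0]+[\dv A,A_0],$$
because $\dv A$ has frequency at most $N$ while $A_0$ has frequency at least $N$.

Next consider $[A_j,E^w_j]$ with $\mu\sim L$. Lemma \ref{strich}(iii) gives $\nu^{-1/6+}L^{1-r}$ if $\lambda_1\le\lambda_2$, and $\nu^{5/6+}L^{-2/3+}\lesssim L^{1/6+}$ otherwise. Both bounds imply \eqref{want}.

Only $\varrho=P_\mu[A^w_j,E^w_j]$ with $\mu\ll L$ remains. For general inputs put $c_\lambda:=\lambda^{s-r}\|P_\lambda\x\|_\lambda$ and $c'_\lambda:=\lambda^{s-r}\|P_\lambda\y\|_\lambda$. By Lemma \ref{strich}(ii), and since $s\ge2/3$,
\begin{align*}
\mu^{s+1}\|K\varrho\|_{L^2_xL^1_t}&\lesssim\mu^{s-1}L^{1-2s}\min(\mu,L^{1/2})\,c_{\lambda_1}c'_{\lambda_2}\\
&\lesssim\min\big((\mu^2/L)^{1/3},(L/\mu^2)^{1/6}\big)\,c_{\lambda_1}c'_{\lambda_2}.
\end{align*}
The sum over $\mu$ is $O(c_{\lambda_1}c'_{\lambda_2})$, and we sum over $\lambda_1\sim\lambda_2$ by Cauchy-Schwarz. This proves \eqref{est-A0}, and with it Theorem \ref{main}.

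\section{Norm inflation: Proof of Theorem \ref{ill}}

We show that the flow at regularity $2/3$ moves a fixed amount of $H^{2/3}$ norm from frequency $n$ to frequency $n^{1/2}$. We then add up many copies. By scaling, we may take $t_0$ to be the time given by Theorem \ref{main} for $s=2/3$ and $R=1$.

Choose $Y_1,Y_2\in\g$ with $[Y_1,Y_2]\ne0$, and a non-zero $\psi\in C_c^\infty(\R^3)$. For large $n$ put
\begin{gather*}
h_n:=e^{inx_1}\psi(x_1,n^{1/2}x'),\qquad b_n:=(in)^{-1}(-\partial_2h_n,\partial_1h_n,0),\\
a_n:=n^{-1/6}(Y_1\re b_n+Y_2\im b_n).
\end{gather*}
Then $\dv a_n=0$, and $\|a_n\|_{H^p}\lesssim n^{p-2/3}$ for every real $p$. The data $(\delta a_n,0)$ are admissible. By Theorem \ref{main} and Taylor's formula, for small $\delta$ they generate a smooth solution
$$A=\delta A^{(1)}+\delta^2A^{(2)}+O(\delta^3)\quad\text{in }C_tH^{2/3}\cap C^1_tH^{-1/3},$$
uniformly in $n$. Expanding \eqref{ym}, \eqref{gauss} in $\delta$ gives
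$$A^{(1)}=\cos(t|D|)a_n,\qquad \dv A^{(2)}(t_0)=-\int_0^{t_0}[A^{(1)}_j,\partial_tA^{(1)}_j]\,dt .$$

Let $z_\pm:=e^{\pm it|D|}b_n$ and $z:=\frac12(z_++z_-)$. Then
$$[A^{(1)}_j,\partial_tA^{(1)}_j]=n^{-1/3}[Y_1,Y_2]\im(\bar z\cdot\partial_tz).$$
Pass to the variables $(x_1,y)=(x_1,n^{1/2}x')$. For $\xi=(n+\zeta_1,n^{1/2}\zeta')$ with $\zeta$ fixed, we have $|\xi|-n\to\zeta_1+|\zeta'|^2/2$. By dominated convergence, both $e^{-in(x_1\pm t)}z_\pm$ and $e^{-in(x_1\pm t)}n^{-1}|D|z_\pm$ converge to $(0,\psi_\pm,0)$ in $L^2(dx_1dy)$, uniformly for $|t|\le t_0$, where
$$\psi_\pm(t,x_1,y):=(e^{\mp it\Delta_y/2}\psi)(x_1\pm t,y).$$
Since $\re\big(\overline{(z_++z_-)}\cdot(z_+-z_-)\big)=|z_+|^2-|z_-|^2$, it follows that
$$\frac1n\int_0^{t_0}\im(\bar z\cdot\partial_tz)\,dt\to q:=\frac14\int_0^{t_0}(|\psi_+|^2-|\psi_-|^2)\,dt\quad\text{in }L^1(dx_1dy).$$
The function $q$ is not zero, because $\int x_1q=-\frac14t_0^2\|\psi\|_{L^2}^2$. Choose a real $\phi\in C_c^\infty$ with $\int q\phi\ne0$, and put $\phi_n:=\phi(x_1,n^{1/2}x')$. Then
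$$\int A^{(2)}(t_0)\cdot\nabla\phi_n\,dx=n^{-1/3}[Y_1,Y_2]\Big(\int q\phi+o(1)\Big),$$
while $A^{(1)}$ is divergence-free and so is orthogonal to $\nabla\phi_n$.

For $p\le1$ we have $\|\nabla\phi_n\|_{H^{-p}}\lesssim n^{-p/2}$. The case $p=2/3$ shows that the Taylor remainder contributes $O(\delta^3n^{-1/3})$. Fix $\delta$ small. The case $p=s$ then gives, for large $n$,
$$\|A(0)\|_{H^s}\lesssim n^{s-2/3},\qquad \|A(t_0)\|_{H^s}\gtrsim n^{s/2-1/3}.$$

By finite speed of propagation, $A$ is supported in a fixed ball for $|t|\le t_0$. Let $A^n$ be the sum of $m:=\lceil n^{1-3s/2}\rceil$ widely separated spatial translates of $A$. Their supports are disjoint, so $A^n$ is again a smooth solution in the temporal gauge. As the separation tends to infinity, the $H^s$ inner product of two different translates tends to zero. So we can arrange that
$$\|A^n(0)\|_{H^s}\lesssim m^{1/2}n^{s-2/3}\sim n^{s/4-1/6},\qquad \|A^n(t_0)\|_{H^s}\gtrsim m^{1/2}n^{s/2-1/3}\sim n^{1/6-s/4}.$$
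Since $s<2/3$, Theorem \ref{ill} follows. \qed

\end{document}
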